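# Bi-Lipschitz Nash models of compact quasianalytic sets

Claude

*Autonomous unpublished manuscript*

## Contents

I. Introduction: 1. Nash models. 2. Examples and an application. 3. Basic notions.

II. Linear equations: 4. The division theorem. 5. Generic solutions.

III. Construction of the model: 6. A regular ring of smooth functions. 7. Stable mappings. 8. Proof of the main theorem.

## Chapter I. Introduction

In this article we show that a compact set defined by quasianalytic equations and inequalities can be carried, by a bi-Lipschitz homeomorphism of the ambient manifold, onto a set defined in the same way by Nash functions. ("Smooth" means $\mathcal C^\infty$, and "Nash" means smooth and semialgebraic.) We fix a compact Nash submanifold $M\subset\mathbb R^\nu$ of dimension $n$, without boundary. Only one property of the defining functions is used:

(0.1) A finite or countable family of smooth functions on $M$ is *tame* if the expansion of the real field by these functions is o-minimal and polynomially bounded.

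(0.2) Any countable family taken from one of the following classes is tame:

(1) *Analytic* functions.

(2) The functions of a given *quasianalytic class* (§3); for example, a quasianalytic Denjoy–Carleman class closed under differentiation [RSW].

(3) The smooth functions *definable* in a given polynomially bounded o-minimal structure.

Mostowski [Mo1] proved that an analytic set germ is ambiently homeomorphic to an algebraic germ. This was extended to function germs in [BPR], and homeomorphisms tangent to the identity were obtained in [BKPR]. Global analytic sets were algebraized in [BKS] under restrictions on their singularities. Coste, Ruiz and Shiota [CRS] showed that an analytic mapping from $M$ to a singular algebraic set is a limit of Nash mappings into that set.

These results depend on Weierstrass preparation or on Noetherian rings of analytic functions. Preparation fails in quasianalytic classes [ABBNZ], [PR], and Noetherianity is not available. So it has been unclear whether quasianalytic singularities have algebraic models at all. The closest result we know of solves one quasianalytic equation in one unknown, locally [BBB]. We obtain Nash models globally, and up to bi-Lipschitz equivalence.

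## 1. Nash models

For a mapping $\Theta:M\to\mathbb R^\nu$, let $\|\Theta\|$ be the larger of $\sup|\Theta|$ and the Lipschitz constant of $\Theta$.

**Theorem 1.1.** *Let $f=(f_1,\dots,f_m):M\to\mathbb R^m$ be tame, and let $V$ be a real algebraic set containing $f(M)$. Then there are a Nash mapping $g:M\to V$ and a bi-Lipschitz homeomorphism $\Psi$ of $M$ such that*
$$\operatorname{sign}(g_i\circ\Psi)=\operatorname{sign}f_i,\qquad i=1,\dots,m.$$
*Moreover, $g$ can be taken arbitrarily close to $f$ in the $\mathcal C^\infty$ topology, with $\|\Psi-\mathrm{id}\|$ arbitrarily small.*

*Remarks 1.2.* (1) We know of no published proof of Theorem 1.1 even for analytic $f$.

(2) The model is a Nash set; we do not claim that it is globally algebraic. Nor do we claim that $g\circ\Psi=f$.

*A substitute for Noetherianity*

Write $\widehat{\mathcal O}_a$ for the ring of Taylor series at $a\in M$.

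**Theorem 1.3.** *Every tame family is contained in a tame (in particular, countable) subring $A$ of $\mathcal C^\infty(M)$ such that:*

*(1) $A$ is Noetherian and regular, and its nowhere vanishing elements are units.*

*(2) The Taylor homomorphism $A\to\widehat{\mathcal O}_a$ is flat, for every $a\in M$.*

We build $A$ by adjoining solutions of linear equations, using the next two theorems.

**Theorem 1.4.** *Let $\mathcal N\subset\mathcal C^\infty(M)^m$ be a set whose components form a tame family. Let $\widehat{\mathcal N}$ be the set of $b\in\mathcal C^\infty(M)^m$ whose Taylor series at each point $a$ lies in the $\widehat{\mathcal O}_a$-module generated by $\mathcal N$. Then $\widehat{\mathcal N}$ is generated over $\mathcal C^\infty(M)$ by finitely many elements of $\mathcal N$.*

**Theorem 1.5.** *Let $Pg=b$ be a finite system of linear equations whose coefficients and right-hand sides belong to a tame family $\mathcal F$. Then the smooth solutions $g$ for which $\mathcal F\cup\{g\}$ is tame are dense among all smooth solutions.*

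For finitely many analytic generators, Theorem 1.4 is due to Malgrange [Ma]; for a single quasianalytic function, see [BM3], [No]. We prove it by formal division along strata, a method of Bierstone and Milman [BM1] (see also [BCM]). Theorem 1.5 extends to solutions of singular equations an idea of Le Gal [LG], that generic smooth functions generate quasianalytic classes.

*Plan of the construction*

As in [CRS], Popescu's theorem then gives $f=F\circ z$, where $F$ is a Nash mapping into $V$ and $z$ takes values in an open subset of a Euclidean space. We can approximate $z$ by polynomials, but this may change the singularities of $F\circ z$. It does not do so if $z$ is transverse to suitable Lipschitz vector fields (§7). In §8 we shrink the set where transversality fails until it is empty.

## 2. Examples and an application

*Example 2.1.* The homeomorphism cannot in general be a $\mathcal C^1$ diffeomorphism. Following Whitney [Wh], consider
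$$xy\,(y-x)\bigl(y-(3+t)x\bigr)\bigl(y-4e^tx\bigr)=0$$
near the origin. The cross-ratios of the five tangent planes along the $t$-axis trace a transcendental curve, which is a $\mathcal C^1$ invariant. For a Nash set this curve would be semialgebraic. A compact example is obtained by pulling the equation back to a small sphere in $\mathbb R^4$.

*Example 2.2.* Polynomial boundedness is necessary. Every other o-minimal expansion of the real field defines the exponential [Mi1]. It therefore defines a smooth function on the circle whose zero set is a half circle, and no Nash function has an arc as its zero set.

*An application: compact subsets of $\mathbb R^n$*

**Corollary 2.3.** *Let $X$ be the zero set of a quasianalytic function $f$ on an open set $U\subset\mathbb R^n$, and suppose that $X$ is compact. Then a bi-Lipschitz homeomorphism of $\mathbb R^n$ takes $X$ onto the zero set of a Nash function defined on a neighbourhood of $X$.*

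*Proof.* Choose a polynomial $\rho$, positive on $X$ and with regular value $0$, such that $\{\rho\ge0\}$ is a compact subset of $U$. Apply Theorem 1.1 to $f$ on $M=\{(x,t):t^2=\rho(x)\}$, and identify the upper half of $M$ with $\{\rho>0\}$. Let $\chi$ be a smooth function with compact support in this set, equal to $1$ near $X$. If $\|\Psi-\mathrm{id}\|$ is small, then $\mathrm{id}+\chi\cdot(\Psi-\mathrm{id})$ is the required homeomorphism. □

## 3. Basic notions

*Quasianalytic classes*

A *quasianalytic class* $\mathcal Q$ consists of a sheaf of algebras of smooth functions on each $\mathbb R^d$, containing the polynomials, with the following properties (cf. [BBB, §2]). It is closed under composition, under local inversion of mappings with invertible Jacobian, and under division by $x_i-\text{const}$ when the quotient is smooth. Moreover, a function of class $\mathcal Q$ that is flat at a point vanishes near that point.

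(3.1) We use the following known facts. In (2)–(4), "definable" refers to a polynomially bounded o-minimal structure, with parameters allowed.

(1) The restrictions of $\mathcal Q$-functions to compact boxes generate a polynomially bounded o-minimal structure [RSW, §5].

(2) The locally definable smooth functions form a quasianalytic class [Mi2].

(3) A decreasing sequence of zero sets of definable smooth functions stabilizes on every compact subset of their common domain. This is proved in [BM3, §6] from resolution of singularities in quasianalytic classes [BM2], [BM3].

(4) If $\varphi,\psi$ are continuous definable functions on a compact set and $\{\varphi=0\}\subset\{\psi=0\}$, then $|\psi|^\kappa\le C|\varphi|$ for some $\kappa,C>0$ (Łojasiewicz's inequality [DM, 4.14]).

A countable increasing union of tame families is tame, because a formula involves only finitely many functions.

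*Generic smoothness*

Given a tame family, let $\mathcal D$ be the ring of smooth functions on $M$ that are definable in the structure it generates. Let $D_1,\dots,D_\nu$ be the orthogonal projections to $TM$ of the coordinate vector fields. The next lemma holds for $\mathcal D$. It also holds for the ring of definable smooth germs at a point of $\mathbb R^d$, with $D_k=\partial/\partial u_k$.

**Lemma 3.2.** *Let $\mathfrak p$ be a prime ideal. Choose $h=(h_1,\dots,h_c)$ in $\mathfrak p$, with $c$ maximal, such that (after renumbering the $D_k$)*
$$\Delta:=\det(D_ih_j)_{i,j\le c}\notin\mathfrak p .$$
*Define vector fields $X_k$ by*
$$X_k\varphi=\det\begin{pmatrix}D_ih_j&D_i\varphi\\ D_kh_j&D_k\varphi\end{pmatrix}.$$
*Then the $X_k$ annihilate $h$ and preserve $\mathfrak p$. Any vector $\sum v_kD_k$ tangent to the manifold $\{h=0,\Delta\ne0\}$ equals $\Delta^{-1}\sum v_kX_k$. If $\varphi$ and all its iterated $X$-derivatives vanish at a point of this manifold, then $\varphi$ vanishes on the manifold near that point.*

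*Proof.* The first assertion follows from the maximality of $c$. For the second, $X_k-\Delta D_k$ is a combination of $D_1,\dots,D_c$, and no nonzero such combination is tangent to the manifold. The third then follows from (3.1)(2). □

**Corollary 3.3.** *Let $Z\neq\emptyset$ be the zero set of an element of $\mathcal D$. There are $\mathfrak p,h,\Delta$ as above, with $h|_Z=0$, and a multiple $\sigma\notin\mathfrak p$ of $\Delta$, such that $S:=Z\setminus\{\sigma=0\}$ has ideal $\mathfrak p$ and is open and closed in $\{h=0,\sigma\ne0\}$. This remains true if $\sigma$ is multiplied by an element outside $\mathfrak p$.*

*Proof.* By (3.1)(3), $Z$ is a finite irredundant union of irreducible zero sets. Let $\mathfrak p$ be the ideal of one of them, and let $\sigma_0\notin\mathfrak p$ vanish on the others. In Lemma 3.2 we may replace $h$ by $\sigma_0h$. Put $\sigma=\sigma_0\Delta$. Openness follows from the last assertion of the lemma. □

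## Chapter II. Linear equations

## 4. The division theorem

We use the notation of Corollary 3.3. For $y\in\mathbb R^c$, put $E_y=\exp(y_1D_1)\circ\dots\circ\exp(y_cD_c)$. For $\varphi\in\mathcal C^\infty(M)$, let $T\varphi\in\mathcal C^\infty(S)[[y]]$ be the Taylor expansion of $\varphi(E_y(s))$ with respect to $y$. Then $T$ is a ring homomorphism, and the coefficients of $T\varphi$ are constant multiples of iterated $D$-derivatives of $\varphi$. Since $(s,y)\mapsto E_y(s)$ is a local diffeomorphism along $S\times\{0\}$, $T\varphi=0$ if and only if $\varphi$ is flat on $S$.

Let $\mathcal E$ be the space of smooth functions on $S$ which, together with all their iterated $X$-derivatives, are $O(|\sigma|^N)$ for every $N$. It is a module over $R:=(\mathcal D/\mathfrak p)[1/\sigma]$.

**Lemma 4.1.** *Every $\sum g_\alpha y^\alpha\in\mathcal E[[y]]$ equals $Tg$, for some $g\in\mathcal C^\infty(M)$ that is flat on $\{\sigma=0\}$.*

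*Proof.* Consider the equation $h(E_y^{-1}(x))=0$. At $y=0$, its Jacobian matrix with respect to $y$ has an inverse of norm at most $C/|\sigma(x)|$. By the contraction principle, if $\epsilon$ is small, there is a smooth solution $y(x)$ on $U=\{|h|<\epsilon\sigma^2\}$ with $|y|\le C|h|/|\sigma|$. Put $s(x)=E_{y(x)}^{-1}(x)$. Then $\sigma(s(x))$ is comparable to $\sigma(x)$, and each derivative of $y$ or $s$ is bounded by a constant times a power of $1/|\sigma|$.

Extend $g_\alpha$ by zero to $\{h=0,\sigma\ne0\}$. By the formula for tangent vectors in Lemma 3.2, all derivatives of $g_\alpha\circ s$ are $O(|\sigma|^N)$ on $U$, for every $N$. Let $\chi$ be a cutoff function on $\mathbb R^c$, equal to $1$ near $0$. For large $\lambda$, the function
$$(g_\alpha\circ s)\;y^\alpha\,\chi(\lambda h/\sigma^2),$$
extended by zero, is smooth on $M$ and flat on $\{\sigma=0\}$. If $|\alpha|\ge1$, its $\mathcal C^{|\alpha|-1}$ norm is $O(1/\lambda)$. With $\lambda=\lambda_\alpha$ large enough, the sum of these functions converges in $\mathcal C^\infty(M)$ to the required $g$. □

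*Proof of Theorem 1.4.* Call a zero set $Z$ *good* if there is a finite subset of $\mathcal N$ such that every $b\in\widehat{\mathcal N}$ is a smooth combination of its elements, modulo functions flat on $Z$. We must show that $M$ is good. The empty set is good. By (3.1)(3), it is enough to show that $Z\ne\emptyset$ is good when all smaller zero sets are.

Apply Corollary 3.3 to $Z$. Order the exponents $(\alpha,i)\in\mathbb N^c\times\{1,\dots,m\}$ lexicographically by $(|\alpha|,\alpha,i)$. The *initial exponent* of a nonzero element of $R[[y]]^m$ is the least exponent in its support. Let $\mathfrak N$ be the set of initial exponents of the $R[y]$-module generated by $T\mathcal N$ (cf. [BM2, §3]).

By Dickson's lemma, $\mathfrak N$ is generated under addition of $\mathbb N^c$ by the initial exponents of finitely many elements $G_j$ of this module. They involve only finitely many $n_1,\dots,n_l\in\mathcal N$. After multiplying $\sigma$ by an element outside $\mathfrak p$, we can assume that the initial coefficients of the $G_j$ are units of $R$. This does not change $\mathfrak N$.

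For each exponent in $\mathfrak N$, choose one product $y^\beta G_j$ having it as initial exponent. These products and the monomials with exponents outside $\mathfrak N$ form a triangular system. Hence any series $B$ with coefficients in an $R$-module has a unique expression
$$B=\sum Q_jG_j+\operatorname{rem}B,$$
where only the chosen products occur and $\operatorname{rem}B$ is supported outside $\mathfrak N$. Each coefficient of $Q_j$ or of $\operatorname{rem}B$ is a fixed $R$-linear form in finitely many coefficients of $B$.

If $B=y^\beta Tv$ with $v\in\mathcal N$, then $\operatorname{rem}B=0$. Otherwise, truncating the $Q_j$ at high order would give an element of the module with initial exponent outside $\mathfrak N$.

Now let $b\in\widehat{\mathcal N}$. Since $Z'=Z\cap\{\sigma=0\}$ is good, we can assume that $b$ is flat on $Z'$. Then $Tb\in\mathcal E[[y]]^m$, by (3.1)(4). At each $s\in S$, the series $Tb(s)$ is a $(y)$-adic limit of real linear combinations of series $y^\beta Tv(s)$, $v\in\mathcal N$. Therefore $\operatorname{rem}Tb=0$.

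It follows that $Tb$ is an $\mathcal E[[y]]$-combination of the $Tn_i$. Lemma 4.1 gives smooth $g_i$, flat on $\{\sigma=0\}$, with $T(b-\sum g_in_i)=0$. Thus $b-\sum g_in_i$ is flat on $S\cup Z'=Z$. □

**Corollary 4.2.** *A matrix with tame entries has closed range as an operator between spaces of smooth functions on $M$.*

*Proof.* The range is $\widehat{\mathcal N}$, where $\mathcal N$ is the set of columns. By Krull's intersection theorem, $\widehat{\mathcal N}$ is defined by linear conditions on finite jets. □

## 5. Generic solutions

We fix the data of Theorem 1.5. Let $\mathcal S$ be the space of smooth solutions, which we can assume nonempty, and let $\mathcal S_0$ be the space of smooth solutions of $Pr=0$. "Definable" refers to the structure generated by $M$ and $\mathcal F$. Its language is countable.

Jets will be taken in charts given by projections onto $n$ of the coordinates. For each $a\in M$, choose one such chart and translate it so that $a$ is the origin. Write $g_a$ for the resulting germ of a function $g$, and $\widehat g_a$ for its Taylor series. Let $\mathcal H(a)$ be the module of formal solutions of $Pr=0$ at $a$. For a tuple $\mathbf a=(a_1,\dots,a_l)$ of distinct points, put $\mathcal H(\mathbf a)=\bigoplus\mathcal H(a_i)$, and let $\mathcal H_k(\mathbf a)$ be its space of $k$-jets.

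**Lemma 5.1.** *Every element of $\mathcal H_k(\mathbf a)$ is the jet of an element of $\mathcal S_0$.*

*Proof.* Using cutoff functions, we reduce to a single point $a$. Let $r$ be smooth, with a given Taylor series in $\mathcal H(a)$. Let $\chi_\epsilon$ be a standard cutoff function at scale $\epsilon$ about $a$. Since $Pr$ is flat at $a$, $P(\chi_\epsilon r)\to0$ in $\mathcal C^\infty$.

By Corollary 4.2 and the open mapping theorem, $P(\chi_\epsilon r)=Pe_\epsilon$ with $e_\epsilon\to0$. The $k$-jets at $a$ of $\chi_\epsilon r-e_\epsilon\in\mathcal S_0$ tend to that of $r$, and a linear subspace of a jet space is closed. □

**Definition 5.2.** A solution $g\in\mathcal S$ is *generic* if, for every $k$, every choice of charts, and every set $C$ definable without parameters,
$$(\mathbf a,j^kg(\mathbf a))\in C\quad\Longrightarrow\quad\dim C\ge\dim\mathcal H_k(\mathbf a).$$

**Lemma 5.3.** *Generic solutions are dense in $\mathcal S$.*

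*Proof.* There are countably many choices of $k$, $l$, charts and $C$; fix one. By Lemma 5.1, the condition $\dim\mathcal H_k(\mathbf a)>\dim C$ is open in $\mathbf a$. The part of $C$ where it holds is therefore a countable union of compact sets $C_0$. The solutions whose jets avoid $C_0$ form an open set. By Baire's theorem, it suffices to show that this set is dense.

Choose a finite-dimensional $E\subset\mathcal S_0$ whose jet evaluation has rank greater than $\dim C$ at every tuple occurring in $C_0$. Decompose $C$ into $\mathcal C^1$ cells, and fix $g\in\mathcal S$. Consider the equations $j^k(g+r)(\mathbf a)=J$, for $((\mathbf a,J),r)\in C\times E$. Near each point of $C_0$, some $\dim C+1$ of them are independent with respect to $r$. Their solutions over $C_0$ thus lie in countably many $\mathcal C^1$ manifolds of dimension less than $\dim E$. The projection to $E$ has measure zero. □

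Derivations of the field $\mathbb R$ will act on power series coefficient by coefficient.

**Lemma 5.4.** *Let $g$ be generic. Let $K$ be the field of real numbers definable from a tuple $t\in\mathbb R^s$ which includes the coordinates of $\mathbf a$. There is $\mu$ such that every element of $\mathcal H(\mathbf a)$ vanishing to order $\mu$ equals $(\partial\widehat g_{a_i})_i$, for some derivation $\partial$ of $\mathbb R$ over $K$.*

*Proof.* Let $\mathcal V$ be the space of all $(\partial\widehat g_{a_i})_i$. The Taylor coefficients of $P$ and $b$ at the $a_i$ lie in $K$, so $\mathcal V\subset\mathcal H(\mathbf a)$. Derivations are the linear forms on $\Omega_{\mathbb R/K}$. Hence $\mathcal V$ is the annihilator of the linear relations among the differentials of the coefficients of the $\widehat g_{a_i}$. The space of $k$-jets of $\mathcal V$ has dimension
$$e_k=\operatorname{trdeg}_KK\bigl(j^kg(\mathbf a)\bigr).$$

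The jet $j^kg(\mathbf a)$ lies in a set of dimension at most $e_k$ that is definable from $t$. Letting $t$ vary, we see that $(\mathbf a,j^kg(\mathbf a))$ lies in a set of dimension at most $e_k+s$ that is definable without parameters. By genericity, $\dim\mathcal H_k(\mathbf a)-e_k\le s$ for all $k$. So $\mathcal V$ is cut out in $\mathcal H(\mathbf a)$ by at most $s$ relations, and each involves only finitely many coefficients. □

*Realization of formal arcs*

Put $\mathbb F=\mathbb R((\tau))$. In the chart at $a$, the $N$-jet of the equation $Pg=b$ at $x$ is a linear system $P_N(x)J=b_N(x)$ for $J=j^Ng(x)$.

**Lemma 5.5.** *Fix $a$, $k$, and distinct nonzero $\widehat x_1,\dots,\widehat x_l\in(\tau\mathbb R[[\tau]])^n$. Let $L_j$ be the projection to $k$-jets of the kernel of $P_N(\widehat x_j)$ over $\mathbb F$. If $N$ is large, then, for every $\mu$, the space $\bigoplus L_j$ is spanned by the tuples $(j^kr(\widehat x_j))_j$, where $r\in(x)^\mu\mathcal H(a)$.*

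*Proof.* The homomorphism $\mathbb R[[x]]\to\mathbb F[[y]]$, $x\mapsto\widehat x_j+y$, is flat. Indeed, it consists of the inclusion in $\mathbb R[[\tau,x]]\cong\mathbb R[[\tau,y]]$, followed by localization and completion at $(y)$. So the image of $\mathcal H(a)$ generates the kernel of $P$ over $\mathbb F[[y]]$. By the Artin–Rees lemma, this kernel has space of $k$-jets $L_j$ when $N$ is large. The image of $(x)^\mu\mathcal H(a)$ generates the same kernel, because some coordinate becomes a unit.

Finally, the span of our tuples is an $\mathbb F[x]$-module. By the Chinese remainder theorem, it is the direct sum of its $l$ projections. □

Fix a generic solution $g$. A *system* at $u^0\in\mathbb R^d$ is a finite set of equations of the following two kinds:

(α) $\varphi(u)=0$, where $\varphi$ is a definable smooth germ at $u^0$;

(β) $u_j=\psi(u_{i_1},\dots,u_{i_n})$, where $\psi$ is a derivative (of order $\geq0$) of a component of some $g_a$, and $u^0_{i_1}=\dots=u^0_{i_n}=0$.

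**Proposition 5.6.** *Every formal solution $\widehat u\in\mathbb R[[\tau]]^d$ of a system, with $\widehat u(0)=u^0$, is the Taylor series of a smooth solution $u(\tau)$.*

*Proof. Step 1: reduction of the equations (β).* These equations involve finitely many pairs $(a,\widehat x)$, consisting of a point and a formal argument. If $\widehat x=0$, we replace the equation by equations (α) saying that its argument is $0$ and its value is constant. Let $(a_j,\widehat x_j)$ be the remaining distinct pairs, and let $k$ bound the orders of the derivatives. Choose $N\ge k$ as in Lemma 5.5, for each of the points that occur.

Introduce new blocks of variables $x_j,J_j$, with formal values $\widehat x_j$ and $j^N\widehat g_{a_j}(\widehat x_j)$. Identify the old arguments and values with the appropriate new variables, by equations (α). It now suffices to make $J_j$ and $j^Ng_{a_j}(x_j)$ agree up to order $k$.

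Choose a projection $\ell_j$ onto some of the jet coordinates of order $\le k$ that is bijective on $L_j$. Over $\mathbb F$, adjoining to $P_N(\widehat x_j)$ the rows of $\ell_j$ gives the same rank as adjoining all coordinates of order $\le k$. Add to (α) the equations $P_N(x_j)J_j=b_N(x_j)$, and the vanishing of every minor of these two matrices that vanishes formally.

Along any smooth solution of (α) with the prescribed Taylor series, the two ranks agree for small $\tau\ne0$. Since $g$ is an exact solution of $Pg=b$, the equations (β) then follow from
$$G_j(u):=\ell_j\bigl(J_j-j^Ng_{a_j}(x_j)\bigr)=0 .$$
Here and below, $u$ is the enlarged tuple of variables. Write $G=(G_j)$.

*Step 2: reduction of the equations (α).* Let $\mathfrak p$ be the prime ideal of definable smooth germs that vanish formally on $\widehat u$. Take $h,\Delta$ from Lemma 3.2. We claim that a smooth arc $u(\tau)$, with Taylor series $\widehat u$ and with $h(u)=0$, satisfies $\varphi(u)=0$ for every $\varphi\in\mathfrak p$.

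On a small closed ball, the common zeros of $\varphi$ and all its $X$-derivatives are those of finitely many of them, by (3.1)(3). Let $\omega\in\mathfrak p$ be the sum of the squares of these. By Lemma 3.2, $\{\omega=0\}$ is relatively open in $\{h=0,\Delta\ne0\}$. So on the closure of
$$C'=\{h=0,\ \Delta\ne0,\ \omega\ne0\},$$
$\omega=0$ implies $\Delta=0$. Thus $|\Delta|^\kappa\le C\omega$ on $C'$. But $\omega(u(\tau))$ is flat and $\Delta(u(\tau))$ is not. Hence $\omega(u(\tau))=0$ for small $\tau$, which proves the claim.

*Step 3: $(h,G)$ has surjective differential over $\mathbb F$ along $\widehat u$.* Apply Lemma 5.4, with $t$ consisting of the $a_j$, $\widehat u(0)$ and the parameters defining $h$. Let $r=(r_a)$ be formal solutions of $Pr=0$ vanishing to high order, and let $\partial$ be a corresponding derivation. The Taylor coefficients of $h$ lie in $K$. Applying $\partial$ to the identities $h(\widehat u)=0$ and $G(\widehat u)=0$ gives
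$$dh(\widehat u)\,\partial\widehat u=0,\qquad dG_j(\widehat u)\,\partial\widehat u=\ell_j\bigl(j^kr_{a_j}(\widehat x_j)\bigr).$$
By Lemma 5.5, $dG(\widehat u)$ is therefore surjective on the kernel of $dh(\widehat u)$. Also $dh(\widehat u)$ is surjective, since $\Delta\notin\mathfrak p$.

*Step 4: solution of $H:=(h,G)=0$.* We use Tougeron's form of the implicit function theorem [To]. Let $v(\tau)$ be any smooth arc with Taylor series $\widehat u$. By Step 3, there is a smooth matrix $B(\tau)$ with $dH(v)B=\delta\cdot I$, where $\delta(\tau)$ is not flat. Then
$$H(v+\delta By)=H(v)+\delta^2\bigl(y+Q(\tau,y)\bigr),$$
where $Q$ is smooth and vanishes to second order at $y=0$. Since $H(v)/\delta^2$ is flat, the right-hand side has a flat zero $y(\tau)$. Take $u=v+\delta By$. □

*Proof of Theorem 1.5.* Let $g$ be generic. Call a smooth germ $\theta$ *describable* if the following holds for each derivative $\psi$ of $\theta$ (including $\theta$) and each formal arc $\widehat\gamma$ at its base point. There is a system with a formal solution $(\widehat\gamma,\widehat\psi\circ\widehat\gamma,\widehat v)$, such that every smooth solution $(\gamma,w,v)$ with this Taylor series satisfies $w=\psi\circ\gamma$.

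Definable smooth germs and the components of the $g_a$ are describable. Let $\mathcal Q$ consist of the smooth functions all of whose germs are describable. We verify that $\mathcal Q$ is a quasianalytic class.

*Composition.* Combine the systems for the derivatives of the inner mapping along $\widehat\gamma$, those for the outer function along the image arc, and the chain rule.

*Inversion.* If $\theta$ is an invertible mapping germ, introduce variables $\eta$ with formal value $\widehat\theta^{-1}\circ\widehat\gamma$. The systems for $\theta$ along this arc force $\theta\circ\eta=\gamma$, so $\eta=\theta^{-1}\circ\gamma$. The higher derivatives of $\theta^{-1}$ along $\gamma$ are rational functions, with nonvanishing denominator, of the derivatives of $\theta$ along $\eta$.

*Division.* Let $\theta=x_1\psi$, with $\theta$ describable. If $\widehat\gamma_1\ne0$, use the expression of $x_1^{|\alpha|+1}\partial^\alpha\psi$ as a polynomial in $x_1$ and the derivatives of $\theta$. It determines $\partial^\alpha\psi\circ\gamma$, because $\gamma_1(\tau)\ne0$ for small $\tau\ne0$. If $\widehat\gamma_1=0$, add the equation $\gamma_1=0$, and use $(\alpha_1+1)\partial^\alpha\psi=\partial^\alpha\partial_1\theta$ on $\{x_1=0\}$.

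*Quasianalyticity.* Let $\theta\in\mathcal Q$ be a function of one variable that is flat at $p$. Take $\widehat\gamma=p+\tau$ and add the equation $w=0$. By Proposition 5.6, $\theta\circ\gamma=0$ for a local diffeomorphism $\gamma$. So the set of flat points of $\theta$ is open, as well as closed. In several variables, restrict to lines.

In every chart, $g$ and the members of $\mathcal F$ belong to $\mathcal Q$. Since $M$ is compact, $\mathcal F\cup\{g\}$ is tame, by (3.1)(1). Lemma 5.3 completes the proof. □

## Chapter III. Construction of the model

## 6. A regular ring of smooth functions

*Proof of Theorem 1.3.* A countable ring carries countably many linear systems, and each solution space has a countable basis of open sets. By repeated use of Theorem 1.5 and countable unions, we obtain a tame ring $A$ containing the given family, with the following property:

(6.1) For every finite linear system over $A$, the solutions in $A$ are dense among the smooth solutions.

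In particular, nowhere vanishing elements of $A$ are units.

Let $I\subset A$ be an ideal. By Theorem 1.4, every element of $I$ is a smooth combination of a fixed finite subset of $I$. By (6.1), it is an $A$-combination of this subset. So $A$ is Noetherian.

Consider the relations among finitely many elements of $A$. By Lemma 5.1 and (6.1), the $k$-jets at $a$ of the relations over $A$ span the $k$-jets of all formal relations, for every $k$. By Krull's theorem, the relations over $A$ generate the formal relations. This is the equational criterion for flatness.

A proper ideal of $A$ has a common zero, since otherwise the sum of the squares of its generators would be a unit. So, for each maximal ideal $\mathfrak m$, there is a point $a$ such that $A_{\mathfrak m}\to\widehat{\mathcal O}_a$ is local and flat. Regularity descends along flat local homomorphisms of Noetherian rings [Mat, Th. 23.7]. □

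The constants in $A$ form a subfield $k$ of $\mathbb R$.

**Corollary 6.2.** *Let $f\in A^m$ take values in a set $V$ defined by polynomial equations over $k$. Then $f=F\circ z$, where $z\in A^d$ maps $M$ into a bounded open semialgebraic set $W\subset\mathbb R^d$, and $F:W\to V$ is Nash.*

*Proof.* By Popescu's theorem [Po], a regular Noetherian algebra over a field of characteristic zero is a filtered colimit of smooth algebras. The homomorphism to $A$ from the $k$-algebra given by the equations of $V$ therefore factors through a smooth algebra $k[u_1,\dots,u_d]/J$. Let $z$ be the image of $u$.

The real zeros of $J$ form a finite disjoint union of Nash manifolds, with a polynomial mapping to $V$. Compose this mapping with the Nash retraction of a tubular neighbourhood [BCR, 8.9.5], and restrict to a large ball. □

**Corollary 6.3.** *Let $I\subset A$ be an ideal, $\varphi\in A$ and $S\subset M$. If $\varphi\in I\widehat{\mathcal O}_a$ for all $a\in S$, then $\sigma_1\varphi\in I$, for some $\sigma_1\in A$ without zeros on $S$.*

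*Proof.* By flatness, $(I:\varphi)\widehat{\mathcal O}_a=\widehat{\mathcal O}_a$ for $a\in S$. Take the sum of the squares of generators of $(I:\varphi)$. □

## 7. Stable mappings

Let $W$ be a Nash submanifold of a Euclidean space, and let $F:W\to\mathbb R^m$ be Nash. An *$F$-field* is a locally Lipschitz semialgebraic vector field on $W$ whose local flow preserves each set $\{F_j=0\}$.

Let $z$ be a smooth mapping from an open subset of $M$ to $W$. We say that $z$ is *$F$-stable on* a set $U$ if there are finitely many $F$-fields $\xi_i$ such that
$$dz(T_aM)+\operatorname{span}\{\xi_i(z(a))\}=T_{z(a)}W,\qquad a\in U .$$

**Lemma 7.1.** *(1) Suppose that $\gamma'(t)=\sum c_i(t)\xi_i(\gamma(t))$, where the $\xi_i$ are $F$-fields and the $c_i$ are continuous. Then each $F_j$ has constant sign along $\gamma$.*

*(2) Let $\Omega\subset W'\subset\mathbb R^d$ be bounded open semialgebraic sets. Let $F'$ on $W'$ and $\pi:\Omega\to W$ be Nash mappings with $F\circ\pi=F'|_\Omega$. Let $z':M\to W'$ be smooth, with $z'(U)\subset\Omega$. If $\pi\circ z'$ is $F$-stable on $U$, then $z'$ is $F'$-stable on $U$.*

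*Proof.* (1) Let $Y=\{F_j=0\}$, and work near a time when $\gamma$ meets $Y$. Let $y$ be a point of $Y$ nearest to $\gamma(t)$. The flow line of $\xi_i$ through $y$ stays in $Y$, so $\xi_i(y)\perp\gamma(t)-y$. Hence
$$|\langle\gamma(t)-y,\gamma'(t)\rangle|\le C|\gamma(t)-y|^2.$$
Gronwall's inequality for $\operatorname{dist}(\gamma,Y)^2$ shows that $\gamma$ stays in $Y$, in both time directions.

(2) Shrink $\Omega$ to the open set where $(v,c)\mapsto d\pi(v)-\sum c_i\,\xi_i\circ\pi$ maps onto the tangent space of $W$. It still contains $z'(U)$. The orthogonal projector onto the kernel of this mapping is semialgebraic and locally Lipschitz. By (1), the $v$-components $\eta_k$ of its columns are $F'$-fields on $\Omega$.

The values of the $\eta_k$ span $d\pi^{-1}(\operatorname{span}\xi_i\circ\pi)$. Together with $dz'(T_aM)$, they therefore span $\mathbb R^d$, for $a\in U$.

The size and the local Lipschitz constant of $\eta_k$ are locally bounded semialgebraic functions on $\Omega$. So they are $O(\varrho^{-N})$ for some $N$, where $\varrho=\operatorname{dist}(\cdot,\mathbb R^d\setminus\Omega)$. The fields $\varrho^{N+1}\eta_k$, extended by zero, are the required $F'$-fields on $W'$. □

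**Lemma 7.2.** *Let $W\subset\mathbb R^d$ be open, let $z:M\to W$ and $\zeta$ belong to a tame family, and let $Z=\{\zeta=0\}$. Suppose that $z$ is $F$-stable on $M\setminus Z$. Put $\varrho=\operatorname{dist}(\cdot,Z)$, or $\varrho=1$ if $Z=\emptyset$. There are $N,C$ such that the following holds for all small $\epsilon$. If $e:M\to\mathbb R^d$ is smooth and*
$$\|e\|_{\mathcal C^2}\le\epsilon,\qquad |e|+|de|\le\epsilon\varrho^{N-1},$$
*then $z+e$ is $F$-stable on $M\setminus Z$, and there is a homeomorphism $\Psi$ of $M$ with $\|\Psi-\mathrm{id}\|\le C\epsilon$ and*
$$\operatorname{sign}F_j\circ(z+e)\circ\Psi=\operatorname{sign}F_j\circ z,\qquad j=1,\dots,m.$$

*Proof.* For $t\in[0,1]$, put $z_t=z+te$. Let $\Lambda_t$ be the matrix function on $M$ with columns $D_kz_t$ and $\xi_i\circ z_t$. It is Lipschitz, uniformly in $t$ and $e$. By (3.1)(4), $\det\Lambda_0\Lambda_0^*\ge c_0\varrho^\kappa$ for some $c_0>0$ and some integer $\kappa\geq 1$.

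Take $N=2\kappa+2$. Since $|\Lambda_t-\Lambda_0|\le C(|e|+|de|)$, we get $\det\Lambda_t\Lambda_t^*\ge c_0\varrho^\kappa/2$ for small $\epsilon$. This proves stability.

Off $Z$, set
$$(v,c)=-\Lambda_t^*(\Lambda_t\Lambda_t^*)^{-1}e .$$
Its size is $O(\epsilon\varrho^{\kappa+1})$, and its local Lipschitz constant is $O(\varrho^{-2\kappa}|e|+\varrho^{-\kappa}|de|)=O(\epsilon)$. Extend it by zero on $Z$. The flow $\Psi_t$ of the time-dependent field $\sum v_kD_k$ then satisfies $\|\Psi_t-\mathrm{id}\|=O(\epsilon)$.

Each curve $\gamma(t)=z_t(\Psi_t(a))$ satisfies $\gamma'=-\sum c_i\xi_i(\gamma)$. Apply Lemma 7.1(1) and take $\Psi=\Psi_1$. □

*Lipschitz stratifications*

We use the following theorem ([Mo2], [Pa]; for the semialgebraic form, see [NV]). Let $X$ be a compact semialgebraic set with finitely many given semialgebraic subsets. Then $X$ has a filtration by closed semialgebraic sets $X^j$ such that $X^j\setminus X^{j-1}$ is empty or a $\mathcal C^2$ manifold of dimension $j$. Its components are the *strata*, and each given subset is a union of strata. Moreover:

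(7.3) (1) A Lipschitz vector field on $X^{j-1}$ that is tangent to the strata extends to such a field on $X^j$.

(2) If $\Pi_x$ is the orthogonal projection onto the tangent space of the stratum through $x$, then
$$|\Pi_x-\Pi_y|\le C|x-y|/\operatorname{dist}(x,X^{j-1}),\qquad x,y\in X^j\setminus X^{j-1}.$$
(The distance to the empty set is taken to be $1$.)

The flow of a Lipschitz field tangent to the strata preserves them.

**Lemma 7.4.** *Let $F$ be a Nash mapping on a Nash manifold $L$, and let $L_0\subset L$ be a Nash submanifold of dimension $j_0$. There are finitely many $F$-fields whose values span $T_xL_0$, for every $x\in L_0$ outside a semialgebraic set of dimension less than $j_0$.*

*Proof.* We can assume that $L$ is bounded. Stratify $X=\overline L$ compatibly with $L$, $L_0$ and the zero sets of the $F_j$. If $w$ is Lipschitz on $X^j$ and vanishes on $X^{j-1}$, then $\Pi w$ is Lipschitz, by (7.3)(2).

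Consequently, a semialgebraic Lipschitz field $v$ on $X^{j-1}$, tangent to the strata, has an extension of the same kind to $X^j$. To see this, extend each component by
$$\tilde v_i(x)=\min_{y\in X^{j-1}}\bigl(v_i(y)+C|x-y|\bigr),$$
and let $v'$ be an extension given by (7.3)(1). Then $\Pi\tilde v=v'+\Pi(\tilde v-v')$ is semialgebraic and Lipschitz.

Start with the fields $\operatorname{dist}(\cdot,X^{j_0-1})\,\Pi e_k$ on $X^{j_0}$, where the $e_k$ are the coordinate vectors, and extend them successively to $X$. They restrict to $F$-fields on $L$, and they span $T_xL_0$ on $L_0\setminus X^{j_0-1}$. □

## 8. Proof of the main theorem

We can assume that $M$ is connected. A *presentation* $(z,F,Z)$ consists of:

- a mapping $z$ from $M$ to a bounded open semialgebraic set $W\subset\mathbb R^d$;
- a Nash mapping $F:W\to V$;
- a set $Z=\{\zeta=0\}\ne M$, such that $z$ is $F$-stable on $M\setminus Z$.

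We require $z$ and $\zeta$ to belong to a specified tame family.

**Proposition 8.1.** *Given a presentation with $Z\ne\emptyset$, there is a presentation $(z',F',Z')$, in a larger tame family, with $Z'\subsetneq Z$. Moreover, $F'\circ z'=F\circ(z+e)$, where $e$ is arbitrarily small in $\mathcal C^\infty$ and satisfies the hypotheses of Lemma 7.2 with arbitrarily small $\epsilon$.*

*Proof.* Take $\mathfrak p,h,\sigma,S$ from Corollary 3.3, and $N$ from Lemma 7.2. Since $Z\ne M$, quasianalyticity gives $c\ge1$. We will take
$$e=\sum_{|\alpha|=N}\lambda_\alpha h^\alpha,\qquad\lambda_\alpha\in\mathbb R^d .$$
As $h$ vanishes on $Z$, Lemma 7.2 applies for all small $\lambda=(\lambda_\alpha)$. Write $\mathbb R^s$ for the space of $\lambda$.

*Step 1: expansion along $S$.* Multiply $\sigma$ by a suitable Jacobian determinant outside $\mathfrak p$. Then $h$ and a tuple $x$ of $n-c$ ambient coordinates are local coordinates at each point of $\{\sigma\ne0\}$, and the $\partial/\partial h_i$ preserve $\mathcal D[1/\sigma]$. For $|\alpha|<N$, put
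$$p_\alpha=\frac1{\alpha!}\sum_{|\beta|\le N}\frac{(-h)^\beta}{\beta!}\,\partial_h^{\alpha+\beta}z\ \in\ \mathcal D[1/\sigma]^d .$$
By Taylor's formula, near each point of $S$,
$$p_\alpha(x,h)\equiv\frac1{\alpha!}\,\partial_h^\alpha z(x,0)\pmod{(h)^{N+1}}.\tag{8.2}$$

Let $p=(p_\alpha)$, and let $\Gamma$ be the real Zariski closure of $p(S)$. It is irreducible, because $\mathfrak p$ is prime. Choose polynomials $q=(q_j)$ vanishing on $\Gamma$, and a polynomial $\mu$ not vanishing identically on $\Gamma$, such that
$$\Gamma^\circ:=\Gamma\setminus\{\mu=0\}=\{q=0,\ \mu\ne0\}$$
and the $dq_j$ are independent on $\Gamma^\circ$. By (8.2), at each point of $S$,
$$z-\sum p_\alpha h^\alpha\in(h)^N,\qquad q_j(p)\in(h)^{N+1}.$$

Apply Theorem 1.3 to our tame family, together with $h$, $\sigma$, the numerators of $p$ and the coefficients of $q$. By Corollary 6.3, there is a multiple $\sigma_1\in A$ of $\sigma$, without zeros on $S$, such that
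$$z=\sum_{|\alpha|<N}p_\alpha h^\alpha+\sum_{|\alpha|=N}w_\alpha h^\alpha,\qquad q_j(p)=\sum_{|\gamma|=N+1}v_{j\gamma}h^\gamma,\tag{8.3}$$
where the $v_{j\gamma}$ and the components of the $w_\alpha$ lie in $A[1/\sigma_1]$.

*Step 2: the new presentation.* After clearing denominators, (8.3) consists of polynomial identities among $z,h,\sigma_1$ and finitely many other elements of $A$. Apply Corollary 6.2. We obtain $z':M\to W_1$, and Nash functions on $W_1$ which satisfy the same identities and pull back to these elements. Denote them by bars. Then $\bar z,\bar h,\bar\sigma_1$ are defined on $W_1$, while $\bar p,\bar w,\bar v$ are defined where $\bar\sigma_1\ne0$.

Put
$$\pi_\lambda=\bar z+\sum_{|\alpha|=N}\lambda_\alpha\bar h^\alpha,\qquad W'=\pi_\lambda^{-1}(W),\qquad F'=F\circ\pi_\lambda .$$
Then $\pi_\lambda\circ z'=z+e$. By Lemmas 7.2 and 7.1(2), $z'$ is $F'$-stable on $M\setminus Z$, for all small $\lambda$.

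*Step 3: a local model.* Define $\Phi:\mathbb R^c\times\Gamma^\circ\times\mathbb R^s\to\mathbb R^d$ by
$$\Phi(y,p,w)=\sum_{|\alpha|<N}p_\alpha y^\alpha+\sum_{|\alpha|=N}w_\alpha y^\alpha .$$
Let $L=\Phi^{-1}(W)$ and $L_0=L\cap\{y=0\}$. Apply Lemma 7.4 to $F\circ\Phi$. The resulting fields span the tangent space of $L_0$ wherever $\theta(p,w)\ne0$, for some polynomial $\theta$ that does not vanish identically on $\Gamma\times\mathbb R^s$. None of these objects depends on $\lambda$.

Let $r$ be the Nash retraction of a tubular neighbourhood $\mathcal U$ of $\Gamma^\circ$. Shrink $\mathcal U$ so that $(r,q)$ is a Nash diffeomorphism onto a neighbourhood of $\Gamma^\circ\times\{0\}$ whose fibres are cubes centred at $0$. Setting the coordinates $q_j$ to zero one at a time, we can write
$$\mathrm{id}-r=\sum G_jq_j,$$
with $G_j$ Nash on $\mathcal U$.

Let $\Omega\subset W'$ be the open set where $\bar\sigma_1\ne0$ and $\bar p\in\mathcal U$. By the second identity in (8.3), $\bar p-r(\bar p)$ is a Nash combination of monomials of degree $N+1$ in $\bar h$. The first identity then gives, on $\Omega$,
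$$\bar z=\Phi\bigl(\bar h,r(\bar p),\bar w'\bigr),$$
where $\bar w'$ is Nash and equals $\bar w$ on $\{\bar h=0\}$. Thus $\pi_\lambda=\Phi\circ\varpi$, where
$$\varpi=\bigl(\bar h,\ r(\bar p),\ \bar w'+\lambda\bigr):\Omega\to L .$$

*Step 4: choice of $\lambda$.* Let
$$S_\lambda=\{a\in S:\ \mu(p(a))\,\theta(p(a),w(a)+\lambda)\ne0\}.$$
For $a\in S_\lambda$, we have $z'(a)\in\Omega$ and $\varpi(z'(a))=(0,p(a),w(a)+\lambda)$. The $y$-component of $\varpi\circ z'$ is the submersion $h$, so $\varpi\circ z'$ is transverse to $L_0$ at $a$. It is therefore $F\circ\Phi$-stable on $S_\lambda$. By Lemma 7.1(2), $z'$ is $F'$-stable on $S_\lambda$.

Since $p(S)$ is Zariski dense in the irreducible set $\Gamma$, there is $a\in S$ with $\mu(p(a))\ne0$ and $\theta(p(a),\cdot)\not\equiv0$. So $S_\lambda\ne\emptyset$ for arbitrarily small $\lambda$. Fix such a $\lambda$.

For large $b$, the expression $\sigma_2=\sigma_1^b\,\mu(p)\,\theta(p,w+\lambda)$ is a real polynomial in elements of $A$, and it vanishes where $\sigma_1$ does. Hence
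$$Z':=Z\setminus S_\lambda=\{\zeta^2+\sigma_2^2=0\}$$
is a zero set in a larger tame family. The fields from Step 2 and from this step together show that $z'$ is $F'$-stable on $M\setminus Z'$. □

*Proof of Theorem 1.1.* Replace $V$ by the Zariski closure of $f(M)$. Apply Theorem 1.3 to $f$ and the coefficients of equations for $V$. Corollary 6.2 gives $f=F\circ z$ with $F:W\to V$. If $f_i\equiv0$, then $F_i\equiv0$.

Let $F_*$ be the product of the remaining $F_i$. By quasianalyticity and connectedness, $\zeta=F_*\circ z$ is not identically zero. The fields $F_*\,\partial/\partial u_k$ show that $z$ is $F$-stable off $Z=\{\zeta=0\}$. So we have a first presentation.

Apply Proposition 8.1 repeatedly. The process reaches $Z=\emptyset$ after finitely many steps. Otherwise, the union of the tame families would be tame and would contain the equations of an infinite strictly decreasing sequence of zero sets, contrary to (3.1)(3).

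For the last presentation $(z,F,\emptyset)$, choose a small $e$ such that $z+e$ is the restriction of a polynomial mapping. Then $g=F\circ(z+e):M\to V$ is Nash.

At each step, including this last one, Lemma 7.2 gives a homeomorphism $\Psi_i$ that matches the signs of the old and new mappings. Given $\epsilon>0$, we make the $i$th change smaller than $2^{-i}\epsilon$ in a metric for the $\mathcal C^\infty$ topology, with $\|\Psi_i-\mathrm{id}\|\le2^{-i}\epsilon$. Then $g$ is within $\epsilon$ of $f$, and the composite $\Psi$ satisfies
$$\|\Psi-\mathrm{id}\|\le\prod_i(1+2^{-i}\epsilon)-1\le\exp(\epsilon)-1 .$$
When this bound is less than $1$, $\Psi$ is bi-Lipschitz. □
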